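\documentclass[10pt,twoside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\one}{{\mathbf 1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{The Speed of Excited Random Walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Excited random walk on $\Z^d$ has drift $\eps/d$ to the right when it
leaves a vertex for the first time, and no drift otherwise. We show
that its speed is strictly increasing in $\eps\in[0,1]$ for every
$d\geq2$. We also find the asymptotics of the speed as $\eps\to0$; in
$\Z^2$ it is $(\pi/4+o(1))\,\eps/\log(1/\eps)$.
\end{abstract}

\maketitle

\section{Excited Random Walk and Its Speed}

Fix $\eps\in[0,1]$. The excited random walk (ERW) on $\Z^d$ is the
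nearest-neighbor walk $X_0=0,X_1,\dots$ which, on its first departure
from a vertex, takes the unit step $e$ with probability
$(1+\eps\,e\cdot e_1)/(2d)$, and on later departures moves like simple
random walk (SRW). Benjamini and Wilson \cite{BW} introduced it and
proved that for $\eps>0$ it is transient when $d\geq2$, that in $\Z^2$
it moves right by at least a constant times $n^{3/4}/\log^{5/4}n$ in
$n$ steps, and that it has positive speed when $d\geq4$. Kozma
\cite{K3,K2} obtained positive speed for $d=3$ and $d=2$. B\'erard and
Ram\'{\i}rez \cite{BR} showed that for every $d\geq2$ the speed
$$v(\eps)=\lim_{n\to\infty}\frac{X_n\cdot e_1}{n}$$
exists almost surely and is deterministic. See \cite{MPRV} for
generalizations and \cite{KZ} for a survey.

Does a stronger bias make the walk faster? Simulations in \cite{BR}
suggest that it does in $\Z^2$. Van der Hofstad and Holmes \cite{HH}
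proved this by the lace expansion for $d\geq9$, and for small $\eps$
when $d=8$, and Pham \cite{P1} gave another approach in high
dimensions. To our knowledge the question has remained open for
$2\leq d\leq8$. We answer it in Theorem~\ref{thm:strict}:
\textit{for every $d\geq2$, the speed is strictly increasing on all of
$[0,1]$.} The main step is to show, by popping cycles, that an excited
walk stopped at a geometric time ends up in the same place, in
distribution, as a Markov chain in a suitable random environment.

We also determine how fast the walk is when the bias is small.
Theorems~\ref{thm:two} and~\ref{thm:three} show that as $\eps\to0$,
$$v(\eps)\sim\frac{\pi\eps}{4\log(1/\eps)}\quad\text{if $d=2$},
\qquad\qquad v(\eps)\sim\frac{\gamma_d\,\eps}{d}\quad\text{if $d\geq3$},$$
where $\gamma_d$ is the escape probability of SRW on $\Z^d$. Pham
\cite{P2} had shown that $v(\eps)=o(\eps)$ for $d=2$, and had proved
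the second formula for $d\geq4$, leaving $d=3$ open.

\section{Monotonicity in $\Z^d$}

Call $\pm e_1$ the \textit{horizontal\/} steps and the others
\textit{vertical}, and call a line parallel to $e_1$ a \textit{row}.
If we give two excited walks the same vertical steps, then they stay
in a common row. But they visit different vertices, so the one on the
left can be pushed past the one on the right. This cannot happen to
walks without memory, and our plan is to remove the memory.

It helps to work with general cookie environments, in the terminology
of Zerner \cite{Z}. An \textit{environment\/} is a family of numbers
$\beta(z,i)\in[-1,1]$, for $z\in\Z^d$ and $i\geq1$. On its $i$th visit
to $z$, the walk takes the step $e$ with probability
$(1+\beta(z,i)\,e\cdot e_1)/(2d)$. We write $\Pr^\beta_x$ and
$\E^\beta_x$ for this walk started at $x$. The ERW has
$\beta(z,i)=\eps\one_{\{i=1\}}$. An environment is \textit{Markovian\/}
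if $\beta(z,i)=b(z)$ does not depend on $i$, and we then identify it
with the function $b$.

Fix $0<s<1$, and let $\tau$ be independent of the walk, with
$\Pr[\tau\geq n]=s^n$ for $n\geq0$. A \textit{payoff\/} is a function
$f:\Z^d\to\R$ of at most linear growth with $f(x+e_1)\geq f(x)$ for
all $x$. Given a payoff, let
$$V_\beta(x)=\E^\beta_x[f(X_\tau)],\qquad
U_\beta(x)=V_\beta(x+e_1)-V_\beta(x-e_1).$$
Thus $U_\beta$ measures how much better it is to step right than left.

\begin{lemma}\label{lem:markov}
If $b$ is Markovian, then $U_b\geq0$. If also $b\geq0$, then
$$U_b(x)\geq\frac{s}{2d}\,U_b(x+e)
\qquad\text{for every $x$ and every unit step $e\neq-e_1$.}$$
\end{lemma}

\begin{proof}
Start two walks at $x-e_1$ and $x+e_1$, and give them the same
vertical steps. When they move horizontally, draw one uniform number
from $[0,1]$, and let a walk at $z$ step right if this number is less
than $(1+b(z))/2$. The walks remain in a common row. The gap between
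them is even, changes by at most $2$ in a step, and stays $0$ once it
is $0$. So they never change order, and $U_b(x)\geq0$.

Now decompose $U_b(x)$ according to whether $\tau=0$ and, if not,
according to the first step of the pair. Every term is nonnegative.
If $b\geq0$ and $e\neq-e_1$, then with probability at least $s/(2d)$
we have $\tau\geq1$ and both walks take the step $e$. Given this, the
expected difference of the payoffs is $U_b(x+e)$.
\end{proof}

The next lemma removes the memory. What matters is that the law of $b$
does not depend on the starting point. The proof uses the cycle
popping of Wilson \cite{W}. There the instructions at each vertex are
identically distributed; we observe that when they are merely
independent, the outcome is a mixture of weighted spanning forests.

\begin{lemma}\label{lem:mixture}
For every environment $\beta$ and every $0<s<1$ there is a probability
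measure $\nu$ on Markovian environments such that
$$\Pr\nolimits^\beta_x[X_\tau=y]=\int\Pr\nolimits^b_x[X_\tau=y]\,d\nu(b)
\qquad\text{for all $x,y\in\Z^d$.}$$
If $\beta\geq0$, then $\nu$ is supported on environments $b\geq0$.
\end{lemma}

\begin{proof}
For $r\in[-1,1]$, let $\pi_r$ be the law of an instruction that says
``stop'' with probability $1-s$, and ``take the step $e$'' with
probability $s(1+r\,e\cdot e_1)/(2d)$. Fix a finite box $\Lambda$. At
each $z\in\Lambda$ place an infinite stack of instructions, the $i$th
from the top having law $\pi_{\beta(z,i)}$, all independent. The
vertices outside $\Lambda$ say ``stop''. A walk that obeys the $i$th
instruction at $z$ on its $i$th visit there ends at a point
distributed as $X_{\tau\wedge\zeta}$, where $\zeta$ is the exit time
from $\Lambda$.

Regard the top instructions as arrows. If some of them form a directed
cycle, we may \textit{pop\/} the cycle by deleting these instructions.
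A ``stop'' is never deleted and almost surely every stack contains
one, so only boundedly many pops are possible. Distinct cycles that
are visible at the same time are disjoint, so popping them commutes.
It follows that all maximal sequences of pops delete the same
instructions. (This is a deterministic statement about stacks; see
\cite{W} or \cite[Section~4.1]{LP}.) Let $N(z)$ be the number of
instructions deleted at $z$, and let $T$ be the final, acyclic,
configuration of top instructions. Following $T$ from $x$ leads to a
vertex that says ``stop'', which we call the \textit{root\/} of $x$.

The walk that reads the original stacks from $x$ ends at the root of
$x$. To see this, erase its loops as they are created, and pop each
one as it is erased. By induction, the instructions along the current
loop-erased path, and the one about to be read, are on top of their
stacks, so these pops are legal. When the walk ends, the top
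instructions lead from $x$ to its endpoint and stop there. No later
pop can affect this path, so it belongs to $T$.

Next we compute the law of $(N,T)$. For $n:\Lambda\to\{0,1,\dots\}$,
let $F_n$ be the event that some sequence of pops deletes exactly the
first $n(z)$ instructions at each $z$. This event depends only on
those instructions. If $t$ is an acyclic configuration, then since the
order of popping is immaterial,
$$\{N=n,\ T=t\}=F_n\cap
\{\text{instruction $n(z)+1$ at $z$ is $t(z)$, for all $z\in\Lambda$}\}.$$
Let $b_n(z)=\beta(z,n(z)+1)$ in $\Lambda$, and $b_n(z)=0$ elsewhere.
By independence,
\begin{equation}\label{eqn:factor}
\Pr[N=n,\ T=t]=\Pr[F_n]\prod_{z\in\Lambda}\pi_{b_n(z)}(t(z)).
\end{equation}
For Markovian $b$, let $Q_b$ be the probability measure on acyclic
configurations with $Q_b(t)$ proportional to
$\prod_{z\in\Lambda}\pi_{b(z)}(t(z))$. By \eqref{eqn:factor}, the law
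of $T$ given $N=n$ is $Q_{b_n}$. The same formula, applied to the
stacks of a Markovian environment $b$, shows that for those stacks $T$
has law $Q_b$. So under $Q_b$ the root of $x$ has the law of
$X_{\tau\wedge\zeta}$ under $\Pr^b_x$. Therefore
$$\Pr\nolimits^\beta_x[X_{\tau\wedge\zeta}=y]
=\sum_n\Pr[N=n]\,\Pr\nolimits^{b_n}_x[X_{\tau\wedge\zeta}=y]
\qquad\text{for all $x,y$.}$$

Replacing $\tau\wedge\zeta$ by $\tau$ changes each side by at most
$s^{\operatorname{dist}(x,\Lambda^c)}$. Let $\Lambda$ increase to
$\Z^d$, and let $\nu$ be a subsequential weak limit of the laws of
$b_N$ on the compact space $[-1,1]^{\Z^d}$. The function
$b\mapsto\Pr^b_x[X_\tau=y]$ is a uniform limit of polynomials, hence
continuous, so $\nu$ satisfies the stated identity. If $\beta\geq0$,
then $b_N\geq0$, and this passes to the limit.
\end{proof}

For walks on $\Z$, Zerner \cite{Z} proved monotonicity in the starting
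point and then monotonicity in the environment (see also Holmes and
Salisbury \cite{HS}). We can now follow that order in any dimension.

\begin{theorem}\label{thm:compare}
Let $d\geq1$. For every payoff and every environment $\beta$ we have
$U_\beta\geq0$. If $\beta\leq\beta'$ coordinatewise, then
$V_\beta\leq V_{\beta'}$, and
$$\lim_{n\to\infty}\frac{\E^\beta_0[X_n\cdot e_1]}{n}\leq
\lim_{n\to\infty}\frac{\E^{\beta'}_0[X_n\cdot e_1]}{n}$$
whenever both limits exist.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:markov} and~\ref{lem:mixture},
$U_\beta=\int U_b\,d\nu(b)\geq0$.

Let $\ell_k(z)$ be the number of visits to $z$ at times $0,\dots,k$,
and let $\beta_k(z,i)=\beta(z,i+\ell_k(z))$ be the environment left
after $k+1$ steps. The $k$th \textit{hybrid\/} walk uses $\beta'$ for
its first $k$ steps and $\beta$ afterwards, always counting visits
from time $0$. The rules for hybrids $k$ and $k+1$ differ only in the
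step from $X_k$ to $X_{k+1}$, which affects the payoff only if
$\tau\geq k+1$. Given this event and $X_0,\dots,X_{k+1}$, both have
expected payoff $V_{\beta_k}(X_{k+1})$. As $k\to\infty$ the expected
payoff of hybrid $k$ tends to $V_{\beta'}(x)$, because $f$ grows at
most linearly. Telescoping gives, for any two environments,
\begin{equation}\label{eqn:hybrid}
V_{\beta'}(x)-V_\beta(x)=\frac1{2d}\sum_{k\geq0}s^{k+1}\,
\E^{\beta'}_x\big[(\beta'-\beta)(X_k,\ell_k(X_k))\;U_{\beta_k}(X_k)\big].
\end{equation}
This is nonnegative when $\beta\leq\beta'$. Finally take
$f(x)=x\cdot e_1$. If $\E[X_n\cdot e_1]/n$ tends to $v$, then
\begin{equation}\label{eqn:abel}
(1-s)\,\E[X_\tau\cdot e_1]=(1-s)^2\sum_{n\geq0}s^n\,\E[X_n\cdot e_1]
\longrightarrow v\qquad\text{as $s\to1$},
\end{equation}
which gives the last assertion.
\end{proof}

In particular $v(\eps)$ is nondecreasing. The inequality
$V_\beta\leq V_{\beta'}$ can also be averaged over random
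environments. So, wherever the speed exists, it is monotone in the
number, the density and the strength of rightward cookies, and in each
of the competing drifts in the model of Holmes \cite{H}.

\section{Strict Monotonicity in $\Z^d$, $d>1$}

From now on $d\geq2$, the walk is the ERW, and $f(x)=x\cdot e_1$. Let
$A_n=\{X_0,\dots,X_{n-1}\}$, and call the time $n$ \textit{fresh\/} if
$X_n\notin A_n$. We write $V(A,x)$ and $U(A,x)$ for $V_\beta(x)$ and
$U_\beta(x)$ in the environment
$\beta(z,i)=\eps\one_{\{i=1,\,z\notin A\}}$, where the vertices of $A$
count as already visited. Let $\varphi=\varphi_s(\eps)=V(\emptyset,0)$,
and define the \textit{delay\/} caused by $A$ to be
$$\delta(A,x)=V(\emptyset,x)-V(A,x)=x\cdot e_1+\varphi-V(A,x).$$
By Theorem~\ref{thm:compare}, delays are nonnegative.

In view of \eqref{eqn:hybrid}, we need to keep $U$ away from $0$ at a
positive fraction of the fresh times as $s\to1$. The idea is that if
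$U(A,x)$ were tiny, then moving right from $x$ would gain almost
nothing. The next $m$ steps would be wasted, causing a delay of about
$mv$. But the average delay is bounded.

\begin{lemma}\label{lem:delay}
Let $s\geq1/2$, $m\geq1$ and $C_m=m(4d)^m$. For all $A$ and $x$,
$$C_m\,U(A,x)\geq(1-s^m)(\varphi-m)-1-\delta(A,x).$$
\end{lemma}

\begin{proof}
By translation we may take $x=0$. Let $b\geq0$ be Markovian, and let
$Z$ be the walk in $b$ from $0$. Let $Y$ be the point in the row of
$Z_m$ that has $Y\cdot e_1\in\{0,1\}$ and is at even distance from
$Z_m$. The vertical steps determine the row and the number of
horizontal steps, so they determine $Y$. Hence the law of $Y$ does not
depend on $b$.

If $Z_m$ equals $Y$ or is to its left, then $V_b(Z_m)\leq V_b(Y)$ by
Lemma~\ref{lem:markov}. Otherwise $V_b(Z_m)-V_b(Y)$ is a sum of at
most $m$ terms $U_b(y)$, with $y$ between $Y$ and $Z_m$. Each such $y$
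can be reached from $0$ in at most $m$ steps, none of them to the
left, so $U_b(y)\leq(4d)^mU_b(0)$ by the same lemma. In both cases
$V_b(Z_m)\leq V_b(Y)+C_mU_b(0)$. Splitting according to whether
$\tau<m$, we get
$$V_b(0)\leq(1-s^m)m+s^m\,\E[V_b(Y)]+C_mU_b(0).$$
Integrate this against the measure $\nu$ that Lemma~\ref{lem:mixture}
provides for the environment with visited set $A$. Since
$V(A,Y)\leq V(\emptyset,Y)\leq1+\varphi$, the result is
$$\varphi-\delta(A,0)\leq(1-s^m)m+s^m(1+\varphi)+C_mU(A,0),$$
which implies the lemma.
\end{proof}

To bound the average delay we use the regeneration structure found by
B\'erard and Ram\'{\i}rez \cite[Propositions~1--3 and Theorem~2]{BR}.

\begin{proposition}\label{prp:regen}
For $d\geq2$ and $0<\eps\leq1$ there are random fresh times
$0<\kappa_1<\kappa_2<\cdots$ with the following properties. The pairs
$(\kappa_{k+1}-\kappa_k,\,X_{\kappa_{k+1}}-X_{\kappa_k})$, $k\geq1$,
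are i.i.d.\ and independent of $(\kappa_1,X_{\kappa_1})$. All moments
of $\kappa_1$ and $\kappa_2-\kappa_1$ are finite, and
$$v(\eps)=\frac{\E[(X_{\kappa_2}-X_{\kappa_1})\cdot e_1]}
{\E[\kappa_2-\kappa_1]}>0.$$
\end{proposition}

It follows that for each $0<\eps\leq1$,
\begin{equation}\label{eqn:B}
B:=\sup_{n\geq0}\big|\E[X_n\cdot e_1]-vn\big|<\infty.
\end{equation}
Indeed, $S_k=X_{\kappa_k}\cdot e_1-v\kappa_k$ has independent centered
increments, and $J=\min\{k\geq1:\kappa_k\geq n\}$ is a bounded
stopping time for the sequence $(\kappa_k,X_{\kappa_k})$. So
$\E[S_J]=\E[S_1]$. Moreover $S_J$ differs from $X_n\cdot e_1-vn$ by at
most $2(\kappa_J-n)$. Summing over the possible values $n-j$ of
$\kappa_{J-1}$ gives
$$\E[\kappa_J-n]\leq\E[\kappa_1]+\sum_{j\geq1}\E[(\kappa_2-\kappa_1-j)^+]
\leq\E[\kappa_1]+\E[(\kappa_2-\kappa_1)^2].$$

\begin{theorem}\label{thm:strict}
For every $d\geq2$, the speed $v(\eps)$ of excited random walk on
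$\Z^d$ is strictly increasing on $[0,1]$. Moreover $v'(\eps)>0$ for
all $0<\eps<1$.
\end{theorem}

\begin{proof}
Apply \eqref{eqn:hybrid} to the ERWs with parameters $\eps$ and
$\eps'$. We have $0\leq U\leq2+2\E[\tau]$, and the law of the first
$k$ steps is continuous in $\eps'$. So $\varphi_s$ is Lipschitz and
differentiable on $[0,1]$, with
\begin{equation}\label{eqn:derivative}
(1-s)\,\varphi_s'(\eps)=\frac{s}{2d}\,
\E\big[\one_{\{\tau\text{ fresh}\}}\,U(A_{\tau+1},X_\tau)\big]\geq0.
\end{equation}

Fix $\eps>0$. If $n$ is fresh, then comparing first steps gives
$$V(A_n,X_n)=V(A_{n+1},X_n)+\frac{s\eps}{2d}\,U(A_{n+1},X_n),$$
so $\delta(A_{n+1},X_n)\leq\delta(A_n,X_n)+U(A_{n+1},X_n)$. By
Lemma~\ref{lem:delay}, at every fresh time
\begin{equation}\label{eqn:fresh}
(C_m+1)\,U(A_{n+1},X_n)\geq(1-s^m)(\varphi-m)-1-\delta(A_n,X_n).
\end{equation}
If $\tau'$ is an independent copy of $\tau$, then
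$\E[V(A_\tau,X_\tau)]=\E[X_{\tau+\tau'}\cdot e_1]$. Since delays are
nonnegative, \eqref{eqn:B} yields
$$\E\big[\one_{\{\tau\text{ fresh}\}}\,\delta(A_\tau,X_\tau)\big]
\leq\E[\delta(A_\tau,X_\tau)]
=2\E[X_\tau\cdot e_1]-\E[X_{\tau+\tau'}\cdot e_1]\leq3B.$$
The drift is $\eps/d$ at fresh times and $0$ at other times, so
$(1-s)\varphi=(s\eps/d)\Pr[\tau\text{ fresh}]$. By \eqref{eqn:abel},
as $s\to1$ we have $\Pr[\tau\text{ fresh}]\to dv/\eps$ and
$(1-s^m)(\varphi-m)\to mv$. Substituting \eqref{eqn:fresh} into
\eqref{eqn:derivative}, we obtain
\begin{equation}\label{eqn:positive}
\liminf_{s\to1}\,(1-s)\,\varphi_s'(\eps)\geq
\frac{(dv/\eps)(mv-1)-3B}{2d\,(C_m+1)}>0,
\end{equation}
once $m$ is chosen large enough in terms of $\eps$ and $d$. Now let
$0\leq\eps_1<\eps_2\leq1$, and let $s\to1$ along a sequence. By
\eqref{eqn:abel} and Fatou's lemma,
$$v(\eps_2)-v(\eps_1)
=\lim_{s\to1}\int_{\eps_1}^{\eps_2}(1-s)\,\varphi_s'(\eps)\,d\eps>0.$$

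For the last assertion we use a result of Pham
\cite[Theorem~1.1]{P2}: for $d\geq2$ the speed is smooth on $(0,1)$,
and $v'(\eps)=\lim_n n^{-1}\partial_\eps\E[X_n\cdot e_1]$ there.
Differentiating the probability of each path shows that
$|\partial_\eps\E[X_n\cdot e_1]|\leq n^2/(1-\eps)$, so the series in
\eqref{eqn:abel} can be differentiated term by term. Thus
$(1-s)\varphi_s'(\eps)\to v'(\eps)$, and \eqref{eqn:positive} applies.
\end{proof}

\section{Speed in $\Z^2$}\label{sec:two}

Let $0<\eps\leq1$ and $\eta=\eps/d$. The walk gains $\eta$ on average
for each vertex that it discovers, so
$$\mu=\eta/v(\eps)$$
should be the average number of visits to a discovered vertex. A
planar random walk with a small constant drift $v$ visits its starting
point about $(2/\pi)\log(1/v)$ times. This suggests the equation
$\mu\approx(2/\pi)\log(\mu/\eta)$, which we will prove with an error
of order $\sqrt\mu$. We count visits by summing the potential kernel
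over the visited set, as Qin \cite{Q} did for a balanced excited walk.

The two lemmas below hold for all $d\geq2$. The constants $C$, and
those implicit in $O(\cdot)$, depend only on $d$. Let $a$ be the
potential kernel of SRW, so that $a(0)=0$ and
$$\frac1{2d}\sum_{|e|=1}a(x+e)-a(x)=\one_{\{x=0\}}.$$
We use the standard expansions \cite[Theorems~4.3.1 and~4.4.4]{LL}.
For $d=2$ we have $a(x)=(2/\pi)\log|x|+c_2+O(|x|^{-2})$. For $d\geq3$
we have $a=G(0)-G$, where the Green's function satisfies
$G(0)=1/\gamma_d$ and $G(x)=c_d|x|^{2-d}+O(|x|^{-d})$. Put
$$g(x)=\tfrac12\big(a(x+e_1)-a(x-e_1)\big).$$
Then $|g(x)|\leq C(1+|x|)^{1-d}$. Ordering points by their distance
from $0$, we deduce that
\begin{equation}\label{eqn:packing}
\sum_{x\in A}|g(x)|\leq C|A|^{1/d}
\qquad\text{for every finite $A\subset\Z^d$.}
\end{equation}

Let $0=\sigma_0<\sigma_1<\cdots$ be the fresh times, and let
$z_k=X_{\sigma_k}$. We look at the walk from a typical discovered
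vertex. Given a large integer $N$, let $I$ be uniform on
$\{0,\dots,N-1\}$ and independent of the walk, and set
$$H=N-I,\qquad y_k=z_{I+k}-z_I,\qquad
D_K=\max_{0\leq k\leq K}|y_k-\eta ke_1|.$$
The points $y_k$ are distinct, and $H$ is uniform on $\{1,\dots,N\}$.
We always let $N\to\infty$ with $\eps$ fixed.

\begin{lemma}\label{lem:identity}
We have $\E[\sigma_N]/N\to\mu$, so $\mu\geq1$. Furthermore
\begin{equation}\label{eqn:identity}
\frac{\E[\sigma_N]}{N}=\E[a(y_H)]-\eta\,\E\Big[\sum_{0\leq k<H}g(y_k)\Big].
\end{equation}
\end{lemma}

\begin{proof}
Since $\sigma_N\leq\kappa_N$, Proposition~\ref{prp:regen} shows that
the sequence $\sigma_N/N$ is almost surely bounded and uniformly
integrable. Together with $X_n\cdot e_1/n\to v$, this implies that
$(z_N\cdot e_1-v\sigma_N)/N\to0$ almost surely and in $L^1$. The
process
$$M_n=X_n-\eta|A_n|e_1$$
is a martingale with bounded increments, and $|A_{\sigma_N}|=N$. So
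$\E[z_N\cdot e_1]=\eta N$, and the first assertion follows.

For any vertex $z$, the conditional mean of $a(X_{n+1}-z)-a(X_n-z)$
given $X_0,\dots,X_n$ is
$\one_{\{X_n=z\}}+\eta\one_{\{n\text{ fresh}\}}\,g(X_n-z)$. These
increments are bounded and $\E[\sigma_N]<\infty$. Taking $z=z_i$, and
applying optional stopping between $\sigma_i$ and $\sigma_N$, we get
$$\E[a(z_N-z_i)]=\E\big[\#\{n<\sigma_N:X_n=z_i\}\big]
+\eta\,\E\Big[\sum_{i\leq j<N}g(z_j-z_i)\Big].$$
The numbers of visits to $z_0,\dots,z_{N-1}$ add up to $\sigma_N$, so
averaging over $i<N$ gives \eqref{eqn:identity}.
\end{proof}

The drift $\eta k$ overtakes the fluctuations $\sqrt{\mu k}$ when $k$
is about $\mu/\eta^2$. So let $k_0=\lceil\mu/\eta^2\rceil$ and
$k_j=2^jk_0$. For $j\geq1$ with $k_{j-1}<N$, the $j$th
\textit{block\/} consists of the indices $k<N$ with
$k_{j-1}\leq k<k_j$, and it is \textit{bad\/} if
$D_{k_j}>\eta k_j/4$. Call an index $k<N$ \textit{exceptional\/} if
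$k<k_0$ or $k$ is in a bad block, and \textit{regular\/} otherwise.
Every regular index satisfies
\begin{equation}\label{eqn:regular}
|y_k-\eta ke_1|\leq\eta k/2.
\end{equation}

\begin{lemma}\label{lem:blocks}
For all large $N$, we have $\E[D_K^2]\leq16\mu K$ whenever $K\leq2N$,
the $j$th block is bad with probability at most $C2^{-j}$, and
$$\eta\,\E\Big[\sum_{k\text{ exceptional}}|g(y_k)|\Big]
\leq C\eta^{1-2/d}\mu^{1/d}.$$
\end{lemma}

\begin{proof}
We have $z_{i+k}-z_i-\eta ke_1=M_{\sigma_{i+k}}-M_{\sigma_i}$, and the
increments of $M$ have conditional second moment at most $1$. By
Doob's inequality,
$$\E[D_K^2]\leq\frac4N\sum_{i<N}\E[\sigma_{i+K}-\sigma_i]
\leq\frac{4K}{N}\,\E[\sigma_{3N}],$$
because each gap between consecutive fresh times is counted at most
$K$ times. For large $N$ we have $\E[\sigma_{3N}]\leq4\mu N$, which
gives the first bound. By Markov's inequality, the $j$th block is bad
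with probability at most $256\mu/(\eta^2k_j)\leq256\cdot2^{-j}$.
Finally, applying \eqref{eqn:packing} to the indices below $k_0$ and
to each bad block, we bound the left side of the last assertion by
$$C\eta k_0^{1/d}+C\eta\sum_{j\geq1}2^{-j}k_j^{1/d}\leq C\eta k_0^{1/d},$$
and $k_0\leq2\mu/\eta^2$.
\end{proof}

\begin{theorem}\label{thm:two}
For excited random walk on $\Z^2$, uniformly in $0<\eps\leq1$,
$$\frac{\eps}{2v(\eps)}=\frac2\pi\log\frac1\eps
+O\Big(\sqrt{\log(2/\eps)}\Big).$$
In particular $v(\eps)=(\pi/4+o(1))\,\eps/\log(1/\eps)$ as $\eps\to0$.
\end{theorem}

\begin{proof}
We estimate the two terms of \eqref{eqn:identity} for large $N$.
Consider the event that $H\geq N^{3/4}$ and $D_N\leq\eta N^{3/4}/2$.
By Lemma~\ref{lem:blocks} it fails with probability at most
$N^{-1/4}+64\mu\eta^{-2}N^{-1/2}$. When it holds,
$\eta H/2\leq|y_H|\leq3\eta H/2$. In any case $|y_H|\leq N$, since
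$\{z_0,\dots,z_N\}$ is connected, and so $|a(y_H)|\leq C\log N$. As
$\E[\log H]=\log N+O(1)$, we find that for large $N$
\begin{equation}\label{eqn:first}
\E[a(y_H)]=\frac2\pi\log(\eta N)+O(1).
\end{equation}

For the second term we compare $\eta g(y_k)$ with $2/(\pi k)$. The
expansion of $a$ gives
$g(x)=(2/\pi)(x\cdot e_1)/|x|^2+O(|x|^{-2})$ for $x\neq0$, and the
gradient of $(x\cdot e_1)/|x|^2$ has length $|x|^{-2}$. So by
\eqref{eqn:regular}, a regular index $k$ in the $j$th block satisfies
$$\Big|\eta g(y_k)-\frac2{\pi k}\Big|
\leq\frac{C\eta\,(1+D_{k_j})}{(\eta k_j)^2}.$$
The expected total of these errors over the $j$th block is at most
$C\sqrt{\mu k_j}/(\eta k_j)\leq C2^{-j/2}$, which is summable. The sum
of $1/k$ over a block is at most $1$, so the expected sum of $1/k$
over the bad blocks is $O(1)$. By Lemma~\ref{lem:blocks}, the terms
$\eta g(y_k)$ with $k$ exceptional contribute $O(\sqrt\mu)$. Since
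$\Pr[H>k]=1-k/N$, we obtain
\begin{equation}\label{eqn:second}
\begin{split}
\eta\,\E\Big[\sum_{0\leq k<H}g(y_k)\Big]
&=\frac2\pi\sum_{k_0\leq k<N}\frac{1-k/N}{k}+O(\sqrt\mu)\\
&=\frac2\pi\log\frac N{k_0}+O(\sqrt\mu).
\end{split}
\end{equation}

Subtract \eqref{eqn:second} from \eqref{eqn:first} and let
$N\to\infty$. By Lemma~\ref{lem:identity}, and because
$\mu/\eta\leq\eta k_0\leq2\mu/\eta$,
$$\mu=\frac2\pi\log(\eta k_0)+O(\sqrt\mu)
=\frac2\pi\log\frac1\eps+O(\sqrt\mu).$$
This forces $\mu\leq C\log(2/\eps)$. Putting that bound back into the
error term proves the theorem.
\end{proof}

\section{Speed in $\Z^d$, $d>2$}

In higher dimensions the potential kernel is bounded, and the whole
second term of \eqref{eqn:identity} is an error term.

\begin{theorem}\label{thm:three}
For excited random walk on $\Z^d$ with $d\geq3$, uniformly in
$0<\eps\leq1$,
$$\frac{\eps}{d\,v(\eps)}=\frac1{\gamma_d}+O(\eps^{1-2/d}).$$
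In particular $v(\eps)=(\gamma_d/d+o(1))\,\eps$ as $\eps\to0$.
\end{theorem}

\begin{proof}
We keep the notation of Section~\ref{sec:two}. Since
$|y_H|\geq\eta H-D_N$, Lemma~\ref{lem:blocks} shows that
$|y_H|\to\infty$ in probability, and so
$\E[a(y_H)]\to G(0)=1/\gamma_d$. By \eqref{eqn:regular}, the regular
indices contribute at most
$$C\eta\sum_{k\geq k_0}(\eta k)^{1-d}\leq C(\eta k_0)^{2-d}\leq C\eta$$
in absolute value to the second term of \eqref{eqn:identity}.
Lemma~\ref{lem:blocks} handles the exceptional indices. Letting
$N\to\infty$ gives $|\mu-1/\gamma_d|\leq C\eta^{1-2/d}\mu^{1/d}$.
Hence $\mu\leq C$, and the theorem follows.
\end{proof}

Some natural strengthenings remain open. The simulations in \cite{BR}
suggest that in $\Z^2$ the speed is convex in $\eps$. We have not
proved even the weaker statement that $v(\eps)/\eps$ is increasing,
which would mean that a stronger bias makes the walk discover new
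vertices at a higher rate. Also, Lemma~\ref{lem:mixture} relies on
$\tau$ being geometric, and our argument does not decide whether
$\E[X_n\cdot e_1]$ is increasing in $\eps$ for each fixed $n$.

\end{document}
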